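\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remi}{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
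\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\good}{\mathrm{good}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1.}}

\title{Semistable reduction for Hurwitz spaces of metacyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Hurwitz space of Galois covers of the projective line with group $\Z/p\rtimes\Z/m$ and $r$ branch points of order prime to $p$, we construct a strictly semistable model over $\Z_p$, projective over $M_{0,r}$, and we determine the components of its special fiber. This extends the theorem of Deligne--Rapoport on $Y_0(p)$, and work of Bouw for $r=4$, to any number of branch points. We also prove a Serre--Tate theorem for Deligne--Mostow families, arithmetic or not, which gives regular models at all $p$-power levels and a mass formula of Eichler--Deuring type.
\end{abstract}

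\maketitle
\tableofcontents

\section*{Introduction}

Hurwitz spaces parameterize the Galois covers of $\PP^1$ with a given group $\Gamma$ and a given type of ramification over $r$ moving points. In characteristic zero they are finite \'etale over $M_{0,r}$, and by Grothendieck's theory of tame covers this remains true at all primes not dividing $|\Gamma|$. A long-standing problem is to describe their reduction at the primes which do divide $|\Gamma|$ (e.g., see \cite{AO} and \cite{BW}).

The basic example is the modular curve $Y_0(p)$. Up to a level $2$ structure, it is the Hurwitz space of covers with dihedral group $\Z/p\rtimes\Z/2$ and four branch points of order $2$. By Deligne--Rapoport \cite{DR} it has a regular model whose special fiber consists of two smooth components crossing at the supersingular points. Bouw \cite{Bouw2} and Bouw--Wewers \cite{BW} found similar pictures for other groups, in particular for metacyclic groups, still with four branch points. In these cases the Hurwitz space is a curve.

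For $r\geqslant 5$ there is no semistable reduction theorem to start from. The theory of local models of Shimura varieties does not apply either, since the Jacobians which occur move in families that are almost always too small. To our knowledge no regular model was available, even for dihedral groups, outside of the few families which are open in a Shimura variety. We solve this problem for metacyclic groups and all $r$.

Fix an odd prime $p$. A \emph{type} is a tuple $\sigma=(\sigma_1,\ldots,\sigma_r)$ of numbers in $(0,1)\cap\frac{1}{p-1}\Z$ whose sum $|\sigma|$ is an integer. Let $m$ be their least common denominator. A \emph{metacyclic cover of type $\sigma$} is a tower $Z\to Y\to\PP^1$, where $Y$ is the smooth projective curve
\[
y^m=\prod_i(x-x_i)^{m\sigma_i}
\]
and $Z\to Y$ is the \'etale cover of degree $p$ defined by a line in $H^1_{\text{\'et}}(Y,\F_p)$ on which $\mu_m$ acts as it does on $dx/y$. Every Galois cover with inertia of order prime to $p$, whose group is $\Z/p\rtimes\Z/m$ with $\Z/m$ acting faithfully, is of this form.

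\begin{thmi}[see Corollaries \ref{cor:semistable} and \ref{cor:degrees}, and Theorem \ref{thm:irreducible}]\label{thmi:main}
Let $r\geqslant 4$, and set $c=r-1-|\sigma|$ and $d=|\sigma|-1$. The Hurwitz space of metacyclic covers of type $\sigma$ has a model $\sH_\sigma$ over $\Z_p$, projective over $M_{0,r}$, with the following properties.
\begin{enumerate}
\item The scheme $\sH_\sigma$ is regular and flat over $\Z_p$. Its special fiber is the sum of two smooth divisors $D_\good$ and $D_\bad$ which are transverse to each other.
\item If $c,d\geqslant 1$, then $D_\good$ and $D_\bad$ are geometrically irreducible and they meet. Their degrees over $M_{0,r}\otimes\F_p$ are
\[
\frac{p^c-1}{p-1}\qquad\text{and}\qquad p^c\cdot\frac{p^d-1}{p-1}.
\]
If $cd=0$, then $\sH_\sigma$ is finite \'etale over $M_{0,r}$.
\end{enumerate}
\end{thmi}

We point out two complements.
\begin{enumerate}[leftmargin=.7cm]
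\item \textbf{Irreducibility in characteristic $p$:} the open set $D_\good\setminus D_\bad$ parameterizes the metacyclic covers of type $\sigma$ in characteristic $p$. So this Hurwitz space is irreducible for $c,d\geqslant1$, although $p$ divides the order of the group.
\item \textbf{Rigidified covers:} if one also fixes a generator of $\mathrm{Gal}(Z/Y)$, the resulting Hurwitz space has a strictly semistable model over $\Z_p[\zeta_p]$, finite over $\sH_\sigma$.
\end{enumerate}
The model $\sH_\sigma$ is the analogue of $Y_0(p)$ rather than of $X_0(p)$. We do not construct a semistable extension over the boundary of $\overline{M}_{0,r}$.

\heading{Smoothness over the Oort--Tate stack}
We define $\sH_\sigma$ as the scheme of subgroups of order $p$ in an eigenspace $G_\sigma$ of the $p$-divisible group of $\Pic^0(Y)$. The group $G_\sigma$ has $cd$ deformation parameters, while $M_{0,r}$ has only $c+d-1$. Nevertheless, the branch points have enough freedom to follow any deformation of a single subgroup of order $p$. This holds well beyond cyclic covers of the line.

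\begin{thmi}[see Theorem \ref{thm:smooth}]\label{thmi:smooth}
Let $H$ be a finite group of order prime to $p$, and $\chi\colon H\to\F_p^\times$ a character. Let $Y\to S$ be a versal family of smooth projective curves with $H$-action, where $S$ is smooth over $\Z_p$. Then the scheme of subgroups of order $p$ in $\Pic^0_{Y/S}[p]^\chi$ is smooth over the stack of group schemes of order $p$.
\end{thmi}

Thus the first part of Theorem \ref{thmi:main} holds for covers of curves of any genus, with inertia of order prime to $p$, and for any group having a normal Sylow subgroup of order $p$.

\begin{remi}
Along $D_\bad\setminus D_\good$ the cover $Z\to Y$ degenerates to a $\mu_p$-torsor, and the absence of obstructions there is essentially due to Wewers \cite{Wewers}. Deformations of $\alpha_p$-torsors are studied by Bouw in \cite{Bouw3}. The point of Theorem \ref{thmi:smooth} is to let the group scheme vary in mixed characteristic, which gives the equation at the crossings. Abramovich--Romagny \cite{AR} construct complete moduli of degree $p$ Galois covers in mixed characteristic, but not regular ones.
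\end{remi}

\heading{Serre--Tate theory for Deligne--Mostow families}
The second part of Theorem \ref{thmi:main} is proved by an induction whose starting point is the case $|\sigma|=2$. These are the families of Deligne--Mostow \cite{DM}, whose complex period domain is a ball. They exist in every dimension, and their monodromy groups are rarely arithmetic or even discrete. We show that at $p$ they still have the local structure of the Shimura varieties of Harris--Taylor \cite{HT}.

\begin{thmi}[see Theorem \ref{thm:ST} and Corollary \ref{cor:regular}]\label{thmi:ST}
Suppose that $|\sigma|=2$ or $|\sigma|=r-2$. Then the completion of $M_{0,r}$ at an $\overline{\F}_p$-point $s$ is the universal deformation space of $G_{\sigma,s}$. For every $e\geqslant1$, the normalization of $M_{0,r}$ in the cover of its generic fiber which trivializes $G_\sigma[p^e]$ is regular.
\end{thmi}

For $r=5$ this covers all types with $cd\neq0$. When $|\sigma|=2$ the dual $G_\sigma^\vee$ has dimension $1$ and height $n=r-2$. Let $M^{\geqslant h}\subseteq M_{0,r}\otimes\overline{\F}_p$ be the subscheme where its formal group has height at least $h$. For $I\subseteq\{1,\ldots,r\}$ write $\sigma_I=\sum_{i\in I}\sigma_i$.

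\begin{thmi}[see Theorem \ref{thm:mass}]\label{thmi:mass}
Suppose that $|\sigma|=2$ and $r\geqslant4$. For $1\leqslant h\leqslant n$ the scheme $M^{\geqslant h}$ is smooth and non-empty of dimension $n-h$, and it is irreducible if $h<n$. Moreover,
\[
\#M^{\geqslant n}=V(\sigma)\prod_{h=1}^{n-1}(p^h-1),\qquad\text{where}\quad V(\sigma)=\frac12\sum_{\sigma_I<1}(-1)^{|I|+1}(1-\sigma_I)^{n-1}.
\]
\end{thmi}

The sum includes $I=\varnothing$. For $\sigma=(\frac12,\frac12,\frac12,\frac12)$ we recover Igusa's count of the $(p-1)/2$ supersingular Legendre curves. For $p=11$ and $\sigma=(\frac25,\ldots,\frac25)$ we have $V(\sigma)=\frac15$, and there are $240$ points.

\begin{remi}
For $r=4$ such counts come from Gauss's hypergeometric equation (see \cite{Bouw2}, and \cite{CP} for mass formulas in one-parameter families). The number $V(\sigma)$ is the degree of a quotient of $(\PP^1)^r$ by $\SL_2$. It should be compared with the complex hyperbolic volumes computed in \cite{McMullen} and \cite{KN}, which we do not use.
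\end{remi}

\heading{Application to homotopy theory}
Gorbounov--Mahowald \cite{GM} and Ravenel \cite{Ravenel} proposed to build analogues of elliptic cohomology from one-dimensional summands of the formal groups of Jacobians. Combining Theorem \ref{thmi:ST} with a theorem of Lurie, we obtain such a theory on the $p$-adic completion of $M_{0,n+2}$ for every height $2\leqslant n\leqslant2p-4$. The logarithm of its formal group is the Schwarz--Christoffel integral (see Corollary \ref{cor:topology}).

\heading{Notation and conventions}
\begin{itemize}[leftmargin=.2in,label=$\diamond$]
\item We write $k=\overline{\F}_p$ and $W=W(k)$.
\item A group scheme of order $p$ is finite locally free of rank $p$. Its Cartier dual is denoted by $(-)^D$. Cohomology with coefficients in a group scheme is fppf cohomology.
\item Automorphisms of a curve act on its cohomology and its Picard scheme by pullback. A character $\chi\colon H\to\F_p^\times$ is identified with its Teichm\"uller lift. When $p\nmid|H|$, we write $(-)^\chi$ for the direct summand on which $h^*=\chi(h)$ for all $h$ in $H$.
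\item A flat scheme of finite type over a discrete valuation ring with perfect residue field is \emph{strictly semistable} if it is regular and its special fiber is a reduced divisor with strict normal crossings.
\end{itemize}

\section{Subgroups of order $p$ in families of Jacobians}

In this section we prove Theorem \ref{thmi:smooth} and deduce semistability. The prime $p=2$ is allowed here.

\subsection{Notation and basic definitions}

\begin{nota}\label{nota:family}
We fix the following:
\begin{itemize}[label=$\diamond$]
\item a finite group $H$ of order prime to $p$, and a character $\chi\colon H\to\F_p^\times$,
\item a smooth connected $\Z_p$-scheme $S$ of finite type,
\item a smooth projective curve $f\colon Y\to S$ with geometrically connected fibers, and an action of $H$ on $Y$ over $S$ which is faithful on each fiber,
\item $J=\Pic^0_{Y/S}$ and $G=J[p^\infty]^\chi$,
\item the ranks $c$ of $(R^1f_*\cO_Y)^\chi$ and $d$ of $(f_*\Omega^1_{Y/S})^\chi$.
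\end{itemize}
\end{nota}

The $p$-divisible group $G$ has height $c+d$, and it has dimension $c$ in characteristic $p$. We call the family \emph{versal} if for every $s$ in $S(k)$ the Kodaira--Spencer map
\[
\kappa\colon T_s(S_k)\to H^1(Y_s,T_{Y_s})^H
\]
is surjective. This holds for \'etale charts of the moduli stacks of curves with $H$-action.

\begin{defn}
Let $S_0(p)$ be the $S$-scheme whose points over $T\to S$ are the closed subgroup schemes $C\subseteq G[p]_T$ of order $p$.
\end{defn}

This is a closed subscheme of a Grassmannian of quotients of $\cO_{G[p]}$, so it is projective over $S$. Its generic fiber is the finite \'etale cover of lines in $(R^1f_*\mu_p)^\chi$, or equivalently in $(R^1f_*\F_p)^\chi$. At a geometric point $s$, such a line is a connected cyclic \'etale cover $Z\to Y_s$ of degree $p$ which is Galois over $Y_s/H$, with $H$ acting on $\mathrm{Gal}(Z/Y_s)$ through $\chi$. As $p\nmid|H|$, the Galois group is $\Z/p\rtimes_\chi H$. So $S_0(p)$ is a model of a Hurwitz space.

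Let $\OT$ be the stack of group schemes of order $p$ over $\Z_p$-schemes. These group schemes are commutative and killed by $p$, and by \cite[Theorem 2]{TO} we have
\begin{equation}\label{eq:OT}
\OT\simeq\big[\Spec\big(\Z_p[a,b]/(ab-w_p)\big)/\Gm\big].
\end{equation}
Here $w_p$ is $p$ times a unit, and $a$ and $b$ have weights $p-1$ and $1-p$. The group attached to $(a,b)$ has equation $x^p=ax$, and $\mu_p$ corresponds to $(w_p,1)$. It is \'etale where $a$ is invertible, multiplicative where $b$ is invertible, and isomorphic to $\alpha_p$ at the geometric points where $a=b=0$. Forgetting everything but $C$ defines a morphism
\[
\rho\colon S_0(p)\to\OT.
\]

\begin{thm}\label{thm:smooth}
If the family is versal, then $\rho$ is smooth.
\end{thm}

\subsection{Deformations of torsors}
To prove Theorem \ref{thm:smooth} we study how the obstruction to lifting a torsor depends on the lift of the curve. Let $A'\to A$ be a surjection of Artinian local $W$-algebras with residue field $k$, whose kernel is killed by the maximal ideal and is identified with $k$. Let $C'$ be a group scheme of order $p$ over $A'$, and put $N'=C'^D$, $N=N'_A$, and $N_0=N'_k$.

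\begin{lem}\label{lem:torsor}
Let $X$ be a smooth projective curve over $A$ with connected special fiber $X_0$. There is a $k$-vector space $\nu$, which is zero if $N_0$ is \'etale and of dimension one otherwise, with the following properties.
\begin{enumerate}
\item For each smooth lift $X'$ of $X$ to $A'$ there is a homomorphism
\[
o_{X'}\colon H^1(X,N)\to\nu\otimes H^1(X_0,\cO),
\]
compatible with $A'$-automorphisms of $X'$, whose kernel is the image of $H^1(X',N')$. This kernel contains the image of $H^1(A,N)$.
\item There is a homomorphism $\omega\colon H^1(X_0,N_0)\to\nu\otimes H^0(X_0,\Omega^1)$, compatible with automorphisms of $X_0$, which is injective if $\nu\neq0$.
\item If two lifts $X'$ and $X''$ differ by $\xi$ in $H^1(X_0,T_{X_0})$, then for all $\tau$ in $H^1(X,N)$
\[
o_{X''}(\tau)-o_{X'}(\tau)=\langle\xi,\omega(\tau|_{X_0})\rangle,
\]
for a suitable sign convention on $\xi$.
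\end{enumerate}
\end{lem}

\begin{proof}
We use the resolution of \cite[\S2.2]{Begueri}. The group $N'=\underline{\Hom}(C',\Gm)$ is a closed subgroup of $P=\mathrm{Res}_{C'/A'}\Gm$. Put $R=P/N'$ and let $\pi\colon P\to R$ be the projection. Both $P$ and $R$ are smooth affine commutative groups, of the same dimension. Set
\[
\nu=\coker(d\pi\colon\Lie P_k\to\Lie R_k).
\]
The kernel of $d\pi$ is $\Lie N_0$, so $\nu$ has the stated dimension.

As $P$ and $R$ are smooth, $H^*(X',N')$ is the \'etale hypercohomology of the complex $K_{X'}=[P\to R]$ in degrees $0$ and $1$, and likewise for $X$. On the \'etale site of $X_0$ we have an exact sequence
\[
0\to[\Lie P_k\to\Lie R_k]\otimes_k\cO_{X_0}\to K_{X'}\to K_X\to0.
\]
Since $X_0$ is a curve, the second hypercohomology of the first term is $\nu\otimes H^1(X_0,\cO)$. Let $o_{X'}$ be the connecting map. Classes coming from $H^1(A,N)=R(A)/\pi P(A)$ lift because $R$ is smooth. This proves (1).

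A $P$-torsor on $X$ is a line bundle on the finite $X$-scheme $X\times C'_A$, so it is trivial Zariski locally on $X$. Hence a class $\tau$ is represented on an affine open cover $\{U_i\}$ by sections $u_i$ in $R(U_i)$ and a cocycle $g_{ij}$ in $P(U_{ij})$ with $u_j=u_i\,\pi(g_{ij})$. The torsor itself is $U_i\times_{u_i,R}P$ over $U_i$. The same description holds on $X_0$. Let $\theta$ be the Maurer--Cartan form of $R_k$. On $X_0$ the form $u_j^*\theta-u_i^*\theta$ has values in the image of $d\pi$. So the $u_i^*\theta$ glue to a form with values in $\nu$. It is independent of choices and additive in $\tau$, and it defines $\omega$.

Suppose that $\nu\neq0$, so that $N_0$ is $\mu_p$ or $\alpha_p$. Let $Z\to X_0$ be a non-trivial torsor, with associated form $\omega_Z$. By the local description of $Z$, its tangent space at a closed point over $x$ has dimension $1$ if $\omega_Z(x)\neq0$ and dimension $2$ otherwise. Now $Z\to X_0$ is finite and $X_0$ is normal, so it has no rational section. Its generic fiber is therefore the spectrum of a field $k(X_0)(u^{1/p})$. Thus $Z$ is generically smooth over $k$, and $\omega_Z\neq0$. This proves (2).

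For (3), choose lifts $u_i'$ and $g_{ij}'$ on $X'$, for $i<j$. Then $o_{X'}(\tau)$ is represented by the image in $\nu\otimes\cO$ of the cochain
\[
u_j'\,(u_i')^{-1}\,\pi(g_{ij}')^{-1}\in\Lie R_k\otimes\cO_{X_0}(U_{ij}).
\]
The curve $X''$ is obtained by regluing the same affine pieces along automorphisms $1+\xi_{ij}$, where $(\xi_{ij})$ represents $\xi$. Compute the cochain for $X''$ in the $i$-th piece, with the same $u_i'$ and $g_{ij}'$. The only change is that $u_j'$ is composed with $1+\xi_{ij}$. This adds $\langle\xi_{ij},u_j^*\theta\rangle$ to the cochain, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Over $\Q_p$ the source of $\rho$ is smooth and the target is \'etale, so $\rho$ is smooth there. It remains to check the infinitesimal criterion at $k$-points. Let $A'\to A$ be as above. Suppose given $s$ in $S(A)$, a group scheme $C'$ of order $p$ over $A'$, and a closed embedding $\iota\colon C'_A\to G_s[p]$. We must lift the pair $(s,\iota)$ to $A'$. Put $X=Y_s$.

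\heading{Step 1: passage to torsors}
By \cite[Proposition 6.2.1]{Raynaud} there is a functorial isomorphism $R^1f_*N\simeq\underline{\Hom}(N^D,\Pic_{X/A})$. As $X$ has an $A$-point, the Leray spectral sequence gives an exact sequence
\[
0\to H^1(A,N)\to H^1(X,N)\to\Hom_A(C'_A,J_s)\to0.
\]
Choose $\tau$ mapping to $\iota$. For $h$ in $H$ the class $h^*\tau-\chi(h)\tau$ lies in $H^1(A,N)$. Since $H^1(k,N_0)=0$, the form $\omega=\omega(\tau|_{X_0})$ lies in $\nu\otimes H^0(X_0,\Omega^1)^\chi$. Choose any lift $s'$ of $s$, which exists as $S$ is smooth. The group $H$ acts on $Y_{s'}$, so Lemma \ref{lem:torsor} (1) shows that
\[
o_{Y_{s'}}(\tau)\in\nu\otimes H^1(X_0,\cO)^\chi.
\]

\heading{Step 2: removing the obstruction}
We claim that this class vanishes for a suitable $s'$. We may assume that $\nu=k$. Since $\iota_k\neq0$, we have $\omega\neq0$ by Lemma \ref{lem:torsor} (2). Contraction with $\omega$ is then an injection $T_{X_0}\to\cO_{X_0}$ whose cokernel has finite support, so it is surjective on $H^1$. It carries the $\psi$-isotypic part to the $\psi\chi$-isotypic part for each irreducible representation $\psi$ of $H$. As $p\nmid|H|$, the map
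\[
\langle-,\omega\rangle\colon H^1(X_0,T_{X_0})^H\to H^1(X_0,\cO)^\chi
\]
is surjective. Moving $s'$ by a tangent vector $v$ changes $Y_{s'}$ by $\kappa(v)$. So the claim follows from versality and Lemma \ref{lem:torsor} (3).

\heading{Step 3: conclusion}
For this $s'$ the class $\tau$ lifts to $H^1(Y_{s'},N')$. We obtain a homomorphism $C'\to J_{s'}[p]$ lifting $\iota$. Its composite with the projection $J_{s'}[p]\to G_{s'}[p]$ still lifts $\iota$, and it is a closed embedding by Nakayama's lemma.
\end{proof}

\subsection{Semistability}
We assume from now on that the family is versal. Let $D_\good$ and $D_\bad$ be the closed subschemes of $S_0(p)$ defined by $a=0$ and by $b=0$. At their geometric points, $C$ is $\mu_p$ on $D_\good\setminus D_\bad$, it is $\Z/p$ on $D_\bad\setminus D_\good$, and it is $\alpha_p$ on the intersection. So $D_\good\setminus D_\bad$ is the part of the special fiber where the $C^D$-torsor over $Y$ is \'etale.

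\begin{cor}\label{cor:semistable}
The scheme $S_0(p)$ is strictly semistable over $\Z_p$. The divisors $D_\good$ and $D_\bad$ are smooth and transverse, and their sum is the special fiber. The scheme of generators of $C$ over $S_0(p)\otimes\Q_p(\zeta_p)$ has a strictly semistable model over $\Z_p[\zeta_p]$ which is finite over $S_0(p)$.
\end{cor}

\begin{proof}
The first two claims are local for the smooth topology, so they follow from Theorem \ref{thm:smooth} and \eqref{eq:OT}. For the last one we proceed as for modular curves in \cite[V.2]{DR}. A non-zero point of $\mu_p$ gives a uniformizer $\varpi$ of $\Z_p[\zeta_p]$ with $\varpi^{p-1}=w_p$. Consider the finite morphism
\[
\big[\Spec\big(\Z_p[\zeta_p][u,v]/(uv-\varpi)\big)/\Gm\big]\to\OT,\qquad(a,b)=(u^{p-1},v^{p-1}),
\]
where $u$ and $v$ have weights $1$ and $-1$. Over $\Q_p(\zeta_p)$ it parameterizes the non-zero solutions $u$ of $x^p=ax$. Its pullback to $S_0(p)$ is smooth over its source, so it is the desired model.
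\end{proof}

\begin{cor}\label{cor:degrees}
The locus in $S_k$ where $\dim\Hom(\alpha_p,G_s)\geqslant j$ has codimension at least $j$. In particular $G$ is ordinary on a dense open subset of $S_k$. Every connected component of $D_{\good,k}$ or $D_{\bad,k}$ maps onto a connected component of $S_k$. The generic degrees of $D_\good$ and $D_\bad$ over $S_{\F_p}$ are $(p^c-1)/(p-1)$ and $p^c(p^d-1)/(p-1)$.
\end{cor}

\begin{proof}
If $\dim\Hom(\alpha_p,G_s)=j\geqslant1$, the subgroups of $G_s$ isomorphic to $\alpha_p$ are parameterized by $\PP^{j-1}$. They form the fiber over $s$ of $D_\good\cap D_\bad$, which has pure dimension $\dim S_k-1$. This gives the first claim, and the second is the case $j=1$.

The group $G_s$ has only finitely many subgroups isomorphic to $\mu_p$ or $\Z/p$. So a connected component of either divisor is generically finite over $S_k$. It is also proper over $S_k$ and of the same dimension, which proves the third claim.

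At ordinary points the map $S_0(p)\to S$ is a finite morphism of regular schemes of equal dimension. It is thus flat, of degree $(p^{c+d}-1)/(p-1)$. Over these points $D_\good$ parameterizes the subgroups of order $p$ of the multiplicative part of $G[p]$, so it is \'etale of degree $(p^c-1)/(p-1)$. Subtracting gives the degree of $D_\bad$.
\end{proof}

For cyclic covers, the generic ordinarity in Corollary \ref{cor:degrees} is known by degeneration arguments (see \cite{Bouw1}).

\section{Serre--Tate theory for Deligne--Mostow families}

In this section we specialize to cyclic covers of the line, and prove Theorems \ref{thmi:ST} and \ref{thmi:mass}.

\subsection{Cyclic covers of the line}

\begin{nota}\label{nota:cyclic}
We fix the following:
\begin{itemize}[label=$\diamond$]
\item a type $\sigma=(\sigma_1,\ldots,\sigma_r)$ with $r\geqslant3$, and its least common denominator $m$,
\item $M=M_{0,r}$ over $\Z_p$, with marked points $x_1=0$, $x_2=1$, $x_3,\ldots,x_{r-1}$, and $x_r=\infty$,
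\item the normalization $Y=Y_\sigma$ of $\PP^1_M$ in the extension $y^m=\prod_{i<r}(x-x_i)^{m\sigma_i}$,
\item $H=\mu_m(\Z_p)$, acting by $\zeta^*y=\zeta y$, and $\chi(\zeta)=\zeta^{-1}$,
\item $G_\sigma=J[p^\infty]^\chi$ and $\sH_\sigma=M_0(p)$.
\end{itemize}
\end{nota}

The cover $Y\to\PP^1_M$ is tame, so we are in the situation of Notation \ref{nota:family}. A tame cover deforms uniquely with its branch divisor $B$. Accordingly, $\kappa$ is the natural isomorphism $H^1(\PP^1,T(-B))\simeq H^1(Y_s,T_{Y_s})^H$, and the family is versal.

A form $g(x)\,dx/y$ is regular if and only if $g$ is a polynomial of degree at most $|\sigma|-2$. Replacing $y$ by $\prod_{i<r}(x-x_i)/y$ exchanges $(\sigma,\chi)$ with $(1-\sigma,\chi^{-1})$, where $1-\sigma=(1-\sigma_i)_i$. Serre duality and the Weil pairing then give
\[
d=|\sigma|-1,\qquad c=r-1-|\sigma|,\qquad G_\sigma^\vee=J[p^\infty]^{\chi^{-1}}=G_{1-\sigma}.
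\]
If $cd=0$, then $G_\sigma$ is \'etale or multiplicative, so $\sH_\sigma\to M$ is finite \'etale.

\subsection{The Serre--Tate theorem}
For the rest of this section we assume that $|\sigma|=2$ and put $n=r-2$. Thus $G_\sigma^\vee$ has dimension $1$ and height $n$. The case $|\sigma|=r-2$ of Theorem \ref{thmi:ST} follows by duality.

\begin{thm}\label{thm:ST}
For $s$ in $M(k)$, the restriction of $G_\sigma^\vee$ to $\widehat{\cO}_{M_W,s}$ is a universal deformation of $G^\vee_{\sigma,s}$.
\end{thm}

\begin{proof}
The deformation space of a $p$-divisible group $E$ over $k$ is formally smooth over $W$, with tangent space $\Lie E\otimes\Lie E^\vee$ (see \cite[Corollaire 4.8]{Illusie}). For $E=G^\vee_{\sigma,s}$ this has dimension $n-1=\dim M_k$. So it suffices to show that the classifying map is surjective on tangent spaces.

The derivative of the map sending a curve to its Jacobian is the transpose of the multiplication of $1$-forms (see \cite[\S2]{OS}). For an $H$-equivariant deformation of the curve, the deformation of the summand $G^\vee_{\sigma,s}$ is the corresponding block of this derivative. So the transpose of our tangent map is
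\[
H^0(Y_s,\Omega^1)^\chi\otimes H^0(Y_s,\Omega^1)^{\chi^{-1}}\to H^0(Y_s,(\Omega^1)^{\otimes2})^H.
\]
The first factor is the line spanned by $dx/y$. Hence this map is injective.
\end{proof}

Recall the Hasse invariants of a one-dimensional formal group over an $\F_p$-scheme $Z_1$, with cotangent bundle $\omega$. One defines closed subschemes $Z_1\supseteq Z_2\supseteq\cdots$ inductively. On $Z_h$ one has $[p](t)=v_ht^{p^h}+\cdots$, where $v_h$ is a section of $\omega^{p^h-1}|_{Z_h}$, and $Z_{h+1}$ is the zero scheme of $v_h$. The section $v_1$ is the $p$-th power operation on the Lie algebra.

We use the following results of Lubin--Tate and Drinfeld (see \cite[\S4]{Drinfeld} and \cite[\S II.1--2]{HT}). Let $E$ be a one-dimensional $p$-divisible group over $k$ whose formal group has height $h$, and let $\Lambda$ be its universal deformation ring.
\begin{enumerate}[leftmargin=1.3cm]
\item[\textbf{(D1)}] Lifts of $v_1,\ldots,v_{h-1}$ form part of a regular system of parameters of $\Lambda/p$.
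\item[\textbf{(D2)}] The scheme of Drinfeld level $p^e$ structures on the universal deformation is regular, and it is finite flat over $\Lambda$. Over $\Lambda[1/p]$ it is the torsor of bases of the $p^e$-torsion.
\end{enumerate}

\begin{cor}\label{cor:regular}
The normalization $M(p^e)$ of $M$ in the $\GL_n(\Z/p^e)$-torsor of bases of $G_\sigma^\vee[p^e]$ over $M_{\Q_p}$ is regular. The same is true with $G_\sigma$ in place of $G_\sigma^\vee$.
\end{cor}

\begin{proof}
The generic fiber is smooth. As $M$ is excellent, normalization commutes with base change to $\Lambda=\widehat{\cO}_{M_W,s}$. By Theorem \ref{thm:ST} and \textbf{(D2)} this base change is the scheme of Drinfeld level structures, which is regular.

For the second claim, let $\gamma$ be the representation of $\pi_1(\Spec\Lambda[1/p])$ on $G_\sigma^\vee[p^e]$. Its determinant is the cyclotomic character, since the top exterior power of a one-dimensional $p$-divisible group over $\Lambda$ is $\mu_{p^\infty}$ (see \cite{Hedayatzadeh}). So the representation on $G_\sigma[p^e]$ is $\gamma'=\det(\gamma)\,{}^t\gamma^{-1}$. To avoid any discrepancy between the two kernels, we use the convention, here and in Theorem \ref{thmi:ST}, that a trivialization of a group of dimension different from one includes a choice of primitive $p^e$-th root of unity. Then $\ker\gamma=\ker\gamma'\cap\ker\det\gamma$. So over $\Lambda$ the two normalizations have isomorphic connected components.
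\end{proof}

\subsection{Height strata and the mass formula}
Let $M^{\geqslant h}\subseteq M_k$ be the scheme $Z_h$ attached to the formal group of $G_\sigma^\vee$.

\begin{thm}\label{thm:mass}
Suppose that $r\geqslant4$. For $1\leqslant h\leqslant n$ the scheme $M^{\geqslant h}$ is smooth and non-empty of pure dimension $n-h$. It is irreducible for $h<n$, and $M^{\geqslant n}$ has $V(\sigma)\prod_{h=1}^{n-1}(p^h-1)$ points.
\end{thm}

To prove this we compactify $M_k$. Let $Q$ be the quotient of $(\PP^1_k)^r$ by $\SL_2$, in the sense of geometric invariant theory, for the line bundle
\[
L=\cO\big((p-1)\sigma_1,\ldots,(p-1)\sigma_r\big).
\]
It is a normal projective variety of dimension $n-1$. A configuration is stable (resp.\ semistable) if every set $I$ of coinciding points has $\sigma_I<1$ (resp.\ $\sigma_I\leqslant1$). The group $\mathrm{PGL}_2$ acts freely on the stable locus, so the image $Q^s$ of this locus is smooth. It is stratified by the spaces $M_{0,r'}$ for the types $\sigma'$ obtained by adding up the weights of coinciding points. The open stratum is $M_k$.

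\begin{lem}\label{lem:degree}
The degree of $Q$ with respect to $L$ is $(p-1)^{n-1}V(\sigma)$.
\end{lem}

\begin{proof}
Put $B=(p-1)j$. A tensor product of symmetric powers of the standard representation of $\SL_2$ has a good filtration, so the dimension of its invariants is the same as in characteristic zero (see \cite[II.4.16 and II.4.21]{Jantzen}). Thus $\dim H^0(L^j)^{\SL_2}$ is the coefficient of $q^B$ in $(1-q)^{1-r}\prod_i(1-q^{B\sigma_i+1})$. For large $j$ this equals
\[
\sum_{\sigma_I<1}(-1)^{|I|}\binom{B(1-\sigma_I)-|I|+n}{n}=\frac1{n!}\sum_{\sigma_I<1}(-1)^{|I|}\Big(z_I-\frac12\Big)^n+O(B^{n-2}),
\]
where $z_I=B(1-\sigma_I)+\frac r2-|I|$.

The sum of $(-1)^{|I|}z_I^n$ over all subsets $I$ is an $r$-fold difference of a polynomial of degree $n<r$, so it is zero. Passing to the complement of $I$ changes the sign of $z_I$, and so it preserves $(-1)^{|I|}z_I^n$. The terms with $\sigma_I=1$ are bounded. Hence $\sum_{\sigma_I<1}(-1)^{|I|}z_I^n$ is bounded. The next term in the binomial expansion gives
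\[
\dim H^0(L^j)^{\SL_2}=V(\sigma)\frac{B^{n-1}}{(n-1)!}+O(B^{n-2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
We extend the formal group over all configurations and intersect its Hasse invariants on $Q$.

\heading{Step 1: extending the formal group}
Let $U$ be the $k$-scheme of $r$-tuples $(\ell_i)$ of non-zero linear forms in $T_0,T_1$. Let $Y^\flat\to\PP^1_U$ be the cover $w^m=\prod_i\ell_i^{m\sigma_i}$, without normalization. Its structure sheaf is $\bigoplus_{j=0}^{m-1}\cO(-2j)\,w^j$. So $Y^\flat\to U$ is a flat projective curve with reduced connected fibers. Its Picard functor is a smooth algebraic space (see \cite[\S8.3--8.4]{BLR}). Let $\Phi$ be the $\chi^{-1}$-part of its formal completion along the identity. Then
\[
\Lie\Phi=H^1(\PP^1,\cO(-2))\,w\otimes\cO_U
\]
is free of rank one, with basis $w/T_0T_1$.

Consider the locus in $U$ over a stratum of $Q^s$ of type $\sigma'$. \'Etale locally on this locus, the pullback of $Y_{\sigma'}$ is a component of the normalization of $Y^\flat$. All the weights of $\sigma'$ are less than $1$, so $w$ still generates its eigensheaf on $Y_{\sigma'}$. Pullback of line bundles therefore gives a map from $\Phi$ to the formal group of $G_{\sigma'}^\vee$ which is bijective on Lie algebras. It is thus an isomorphism.

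\heading{Step 2: descent to $Q$}
Using the basis $w/T_0T_1$, we regard the Hasse invariant $v_h$ of $\Phi$ as a function on $Z_h\subseteq U$. The group $\SL_2$ acts on $Y^\flat$ and fixes this basis. Rescaling each $\ell_i$ by $\lambda_i$ lifts to $Y^\flat$ by $w\mapsto\lambda w$, where $\lambda^m=\prod\lambda_i^{m\sigma_i}$. So $Z_h$ is stable under $\SL_2\times\Gm^r$, and $v_h$ is an invariant section of $L^{(p^h-1)/(p-1)}$ on the image of $Z_h$ in $(\PP^1)^r$.

The $p$-th power operation on $\Lie\Phi$ is the Frobenius on $H^1(Y^\flat,\cO)$. Hence $v_1$ is the coefficient of $(T_0T_1)^{p-1}$ in $\prod_i\ell_i^{(p-1)\sigma_i}$. The orbit closure of a strictly semistable configuration contains one for which this product is $(T_0T_1)^{p-1}$. So $v_1$ does not vanish at any strictly semistable point. It follows that $L$ descends to an ample line bundle on $Q$. It also follows that for $h\geqslant2$ the scheme $Z_h$ defines a closed subscheme $Q^{\geqslant h}$ of $Q$ contained in $Q^s$. We set $Q^{\geqslant1}=Q$. By \textbf{Step 1} we have $Q^{\geqslant h}\cap M_k=M^{\geqslant h}$.

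\heading{Step 3: smoothness}
Let $z$ in $Q^s(k)$ be a point of height $h$, lying on a stratum $M_{0,r'}$. By \textbf{Step 1} we have $h\leqslant r'-2$. In particular $Q^{\geqslant n}=M^{\geqslant n}$. By Theorem \ref{thm:ST} and \textbf{(D1)}, local lifts of $v_1,\ldots,v_{h-1}$ have independent differentials at $z$ after restriction to the stratum. So they have independent differentials on $Q^s$. Thus for $2\leqslant h\leqslant n$ the scheme $Q^{\geqslant h}$ is smooth of pure dimension $n-h$.

\heading{Step 4: conclusion}
Each $Q^{\geqslant h+1}$ is the divisor of a section of the ample bundle $L^{(p^h-1)/(p-1)}$ on the normal projective scheme $Q^{\geqslant h}$. By induction $Q^{\geqslant h}$ is non-empty for $h\leqslant n$. It is also connected for $h<n$, by the lemma of Enriques--Severi--Zariski. The open subset $M^{\geqslant h}$ contains $Q^{\geqslant n}$, so it is non-empty, and it is irreducible for $h<n$. Finally,
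\[
\#M^{\geqslant n}=\deg Q^{\geqslant n}=(L^{n-1})\prod_{h=1}^{n-1}\frac{p^h-1}{p-1},
\]
and we conclude by Lemma \ref{lem:degree}.
\end{proof}

\section{Components of the special fiber and further applications}

We now return to arbitrary types and complete the proof of Theorem \ref{thmi:main}. We then give the application to homotopy theory. We keep Notation \ref{nota:cyclic}.

\subsection{Covers with nilpotent Frobenius}
Let $\Nil_\sigma\subseteq M_k$ be the closed subset where the Frobenius $F$ is nilpotent on $H^1(Y_s,\cO)^\chi=\Lie G_{\sigma,s}$. Equivalently, $G_{\sigma,s}$ has no subgroup isomorphic to $\mu_p$.

\begin{prop}\label{prop:nilpotent}
The set $\Nil_\sigma$ is empty if $d=0$. If $d\geqslant1$, it is non-empty of pure dimension $d-1$.
\end{prop}

The proof follows the boundary induction of Faber--van der Geer \cite{FvdG} and Glass--Pries \cite{GP}, with Theorem \ref{thm:mass} as its base case. We first recall a standard form of purity.

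\begin{lem}\label{lem:purity}
Let $E$ be a vector bundle of rank $c$ on an irreducible $k$-variety $X$, and $F$ a $p$-linear endomorphism of $E$. Each irreducible component of the locus where $F$ is nilpotent has codimension at most $c$.
\end{lem}

\begin{proof}
Let $j\leqslant c$ be the generic rank of $F^c$. We show by induction that the codimension is at most $j$. This is clear if $j=0$. Otherwise let $X^\circ$ be the open set where $F^c$ has rank $j$. The group scheme $E^{F=1}$ is affine and \'etale over $X$. The $\F_p$-linearly independent $j$-tuples form an open and closed subscheme of its $j$-th power, and this subscheme is a $\GL_j(\F_p)$-torsor over $X^\circ$. Hence $X^\circ\to X$ is affine, and $X\setminus X^\circ$ is empty or of pure codimension one. Apply the induction hypothesis to its components.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nilpotent}]
If $d=0$, then $G_\sigma$ is multiplicative and non-zero. If $c=0$, then $\Nil_\sigma=M_k$ has dimension $d-1$. These cases include $r=3$. If $d=1$ and $r\geqslant4$, then $\Nil_\sigma=M^{\geqslant r-2}$ is finite and non-empty by Theorem \ref{thm:mass}. So assume that $d\geqslant2$, and argue by induction on $r$.

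The stack of admissible $H$-covers of type $\sigma$ over $k$ is smooth and proper, with coarse space $\overline{M}_{0,r}$ (see \cite{ACV}). On it $H^1(Y,\cO)^\chi$ is a vector bundle of rank $c$ with a $p$-linear endomorphism $F$. Let $\overline{\Nil}\subseteq\overline{M}_{0,r}$ be the closed subset where $F$ is nilpotent. By Lemma \ref{lem:purity}, applied on \'etale charts, all its components have dimension at least $r-3-c=d-1$.

\heading{Step 1: the boundary has dimension at most $d-2$}
Let $Y\to X$ be an admissible cover of a singular stable curve. A node of $X$ separates the marked points into sets $I$ and $I^c$, and the cover is unramified over it exactly when $\sigma_I$ is an integer.

Suppose there is such a node. Then $Y$ is a union of two curves $Y_1$ and $Y_2$ meeting in a free $H$-orbit $O$. Each connected component of $Y_i$ is stabilized by a non-trivial inertia group, and $\chi$ is faithful. So $H^0(Y_i,\cO)^\chi=0$. The line $H^0(O,\cO)^\chi$, on which $F$ is bijective, then injects into $H^1(Y,\cO)^\chi$. Thus the point is not in $\overline{\Nil}$.

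Suppose instead that all nodes are ramified. The functions on the fiber over a node have zero $\chi$-part. So, compatibly with $F$,
\[
H^1(Y,\cO)^\chi=\bigoplus_vH^1(Y_v,\cO)^\chi,
\]
where $Y_v$ is the preimage of the component $X_v$ of $X$. The cover $Y_v\to X_v$ is induced from a connected cover of some type $\sigma_v$, which has fewer than $r$ entries. The weight of a node in $\sigma_v$ is the fractional part of the total weight beyond that node. The two weights at a node add up to $1$, so the numbers $d_v=|\sigma_v|-1$ add up to $d$. The intersection of $\overline{\Nil}$ with the stratum of $X$ is $\prod_v\Nil_{\sigma_v}$. By induction it is empty or of dimension $\sum_v(d_v-1)\leqslant d-2$.

\heading{Step 2: dimension}
By \textbf{Step 1}, no component of $\overline{\Nil}$ lies in the boundary. Each component is proper of positive dimension, and $M_k$ is affine. So it meets the boundary divisor, and does so in codimension one. By \textbf{Step 1} again, its dimension is $d-1$.

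\heading{Step 3: non-emptiness}
Let $I$ be the shortest initial segment with $\sigma_I>1$. Then $1<\sigma_I<2$, and $\sigma_{I^c}>1$ because $|\sigma|\geqslant3$. So $I$ and $I^c$ have at least two elements each, and they define a boundary stratum with one ramified node. The two values of $d_v$ are $1$ and $d-1$. By induction $\overline{\Nil}$ meets this stratum. Hence $\Nil_\sigma$ is non-empty by \textbf{Step 2}.
\end{proof}

\subsection{Irreducibility}

\begin{thm}\label{thm:irreducible}
If $c,d\geqslant1$, then the divisors $D_\good$ and $D_\bad$ of $\sH_\sigma$ are geometrically irreducible, and they meet.
\end{thm}

\begin{proof}
By Proposition \ref{prop:nilpotent} there is a point $s$ in $\Nil_\sigma(k)$. The fiber of $D_\good$ over $s$ consists of the subgroups of $G_{\sigma,s}$ isomorphic to $\alpha_p$. It is non-empty as $c\geqslant1$, it is the image of a projective space, and it lies in $D_\bad$. By Corollary \ref{cor:degrees}, every connected component of $D_{\good,k}$ meets this connected fiber. So $D_{\good,k}$ is connected. It is smooth by Corollary \ref{cor:semistable}, hence irreducible.

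Next apply Proposition \ref{prop:nilpotent} to $1-\sigma$, for which the roles of $c$ and $d$ are exchanged. We get a point $s$ such that $G^\vee_{\sigma,s}$ has no multiplicative part. Then $G_{\sigma,s}$ has no subgroup isomorphic to $\Z/p$. So the fiber of $D_\bad$ over $s$ again consists of the subgroups isomorphic to $\alpha_p$, and the same argument applies.
\end{proof}

For $m=2$, irreducibility over the ordinary locus also follows from the monodromy theorem of Achter--Pries \cite{AP} for hyperelliptic curves.

\subsection{Application to homotopy theory}
We use the following theorem of Lurie (see \cite[Theorem 8.1.4]{BL}). Let $X$ be a separated scheme of finite type over $\Z_p$ with a one-dimensional $p$-divisible group $E$ of constant height. Suppose that $E$ is a universal deformation at each closed point of the special fiber. Then the \'etale site of the $p$-adic completion of $X$ carries a sheaf of even weakly periodic $E_\infty$-rings, with $\pi_0=\cO$ and with formal group that of $E$.

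\begin{cor}\label{cor:topology}
Let $p$ be odd and $2\leqslant n\leqslant2p-4$. There are types $\sigma$ with $r=n+2$ and $|\sigma|=2$. For each of them, the $p$-adic completion of $M_{0,n+2}$ carries a sheaf of even weakly periodic $E_\infty$-rings whose formal group is that of $G_\sigma^\vee$. This formal group attains every height from $1$ to $n$. \'Etale locally on the $p$-adic completion of the space of distinct points $x_1,\ldots,x_r$ in $\mathbb{A}^1$, its pullback is given by the group law with logarithm
\[
\int_0^t\prod_{i=1}^r(1-x_iu)^{-\sigma_i}\,du.
\]
\end{cor}

\begin{proof}
The bounds on $n$ allow one to write $2(p-1)$ as a sum of $n+2$ integers between $1$ and $p-2$. This gives the type. The sheaf exists by Theorem \ref{thm:ST} and Lurie's theorem, and all heights occur by Theorem \ref{thm:mass}.

After extracting an $m$-th root of a unit, the pullback of $Y$ is the curve $y^m=\prod_{i\leqslant r}(x-x_i)^{m\sigma_i}$. Put $t=1/x$ and $w=yt^2$. Then $w^m=\prod_i(1-x_it)^{m\sigma_i}$, and $t$ is a coordinate along the section $(t,w)=(0,1)$. Compose the Abel--Jacobi map at this section with the projection from the formal group of $J$ to that of $G_\sigma^\vee$. A generating invariant differential pulls back to $-dx/y=dt/w$, which does not vanish at $t=0$. So the composite is an isomorphism of formal schemes, and the logarithm in the coordinate $t$ is $\int dt/w$.
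\end{proof}

\end{document}
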